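\documentclass[11pt, oneside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,esint,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bu}{\mathbf{u}}

\begin{document}

\title{The optimal growth order of Betti numbers under nonnegative Ricci curvature and a lower sectional curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a complete $n$-manifold ($n\ge4$) with nonnegative Ricci curvature and sectional curvature at least $-1$, we prove that the homology carried by a ball of radius $r\ge1$ has rank at most $C(n,\varepsilon)r^{n-2+\varepsilon}$ for every $\varepsilon>0$. No noncollapsing is assumed. The previous bound, due to Shen and Wei, was $C(n)r^n$. We also construct manifolds with positive Ricci curvature and bounded sectional curvature on which this rank is $r^{n-2-o(1)}$ in every degree from $2$ to $n-2$. Thus the optimal growth order is $n-2$. For closed manifolds with a lower Ricci bound and bounded diameter, this determines the optimal power of the sectional curvature bound in Gromov's Betti number theorem.
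\end{abstract}

\section{Introduction}

Gromov \cite{G} bounded the total Betti number of a complete manifold of nonnegative sectional curvature in terms of its dimension. He also bounded that of a closed manifold in terms of its dimension, its diameter and a lower sectional curvature bound. This raises a basic problem: {\it How much topology can a manifold of nonnegative Ricci curvature carry?}

In degrees $1$ and $n-1$ there are bounds depending only on $n$ \cite{An1,SS}. In the other degrees there are none, by the examples of Sha and Yang \cite{SY} and of Perelman \cite{P}. An open manifold may even have infinite Betti numbers \cite{SW,Me}. Abresch and Gromoll \cite{AG} ruled this out when the sectional curvature is bounded below and the diameter growth is $o(r^{1/n})$. Recently Jiang \cite{J} presented examples with the same curvature bounds, infinite Betti numbers and almost quadratic volume growth, and asked whether quadratic growth forces finiteness.

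These works concern the threshold at which infinite topology appears. We consider instead how much topology there can be when no growth condition is imposed. Fix any field of coefficients and put
\[b_k(p,r)=\operatorname{rank}\big(H_k(B_r(p))\to H_k(M)\big).\]
Using Gromov's method, Shen and Wei \cite{SW} showed that $\Ric\ge0$ and $\sec\ge-1$ imply
\[\sum_kb_k(p,r)\le C(n)(1+r)^n.\]
This is the number of unit balls needed to cover $B_r(p)$, and to our knowledge the exponent has not been improved since. So the problem takes a precise form: {\it What is the largest possible growth order of $b_k(p,r)$?} We show that it is $n-2$.

\begin{theorem}\label{th1}
Let $n\ge4$, $\varepsilon>0$, $\kappa\ge0$ and $r\ge1$. If $M^n$ is a complete Riemannian manifold with $\sec\ge-1$ and $\Ric\ge-\kappa r^{-2}$, then for every $p\in M$
\[\sum_kb_k(p,r)\le C(n,\kappa,\varepsilon)\,r^{n-2+\varepsilon}.\]
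\end{theorem}

\begin{theorem}\label{th2}
Let $n\ge4$ and $\beta(r)=r^{n-2}\exp\big(-n(\log r)^{1-\frac1{2n}}\big)$.
\begin{enumerate}[\rm(1)]
\item There is a complete open $n$-manifold with $\Ric>0$ and $|\sec|\le1$, and a point $p$ in it, such that $b_k(p,r)\ge\beta(r)$ for all $2\le k\le n-2$ and all large $r$.
\item For every large $r$ there is a closed $n$-manifold with $\Ric>0$, $|\sec|\le1$ and diameter at most $r$, such that $b_k\ge\beta(r)$ for all $2\le k\le n-2$.
\end{enumerate}
\end{theorem}

Rescaling gives the following form of Gromov's theorem.

\begin{corollary}\label{cor}
A closed $n$-manifold ($n\ge4$) with $\Ric\ge-(n-1)$, diameter at most $D$ and $\sec\ge-K$, where $K\ge0$, satisfies
\[\sum_kb_k(M)\le C(n,D,\varepsilon)\,(1+K)^{\frac{n-2}2+\varepsilon}\]
for every $\varepsilon>0$. For each $2\le k\le n-2$, no such bound on $b_k$ holds with an exponent below $\frac{n-2}2$, even if $\Ric>0$ and $|\sec|\le K$.
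\end{corollary}

The upper and lower bounds differ by a factor $r^{o(1)}$. We do not know whether $\varepsilon$ can be removed.

The exponent says that topology is a phenomenon of codimension two. In the noncollapsed case this is what the quantitative stratification of Cheeger--Naber \cite{CN} and Cheeger--Jiang--Naber \cite{CJN} suggests. That theory relies on tangent cones being metric cones, which fails under collapse. In fact, Pan and Wei \cite{PW} found collapsed limits whose singular set has larger Hausdorff dimension than their regular set. Our substitute is the following fact.
\vspace{0.2cm}

\noindent{\bf Subharmonicity:} {\it If $G$ is a positive harmonic function on a domain in an $N$-dimensional space with $\Ric\ge0$, $N\ge3$, then $|\nabla\log G|^{N-2}$ is subharmonic.}
\vspace{0.2cm}

This inequality underlies the monotonicity formulas of Colding--Minicozzi \cite{CM}, Agostiniani--Fogagnolo--Mazzieri \cite{AFM} and Gigli--Violo \cite{GV}. We use it differently. For a Green function with pole $x$, the function $|\nabla\log G|^{N-2}$ is bounded by a multiple of the Euclidean kernel $d(x,\cdot)^{2-N}$, however collapsed the space is. Averaging over the poles and applying the maximum principle, we find that the gradients of harmonic functions cannot all vanish on a set of dimension greater than $N-2$.

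In Section 2 we deduce that there are enough pairs of functions with independent gradients. In Section 3 we combine these at all scales with random coefficients. The result is almost linear on all but $O(r^{n-2+\varepsilon})$ unit balls, and a Morse inequality finishes the proof of Theorem \ref{th1}. Theorem \ref{th2} is proved in Section 4.

\section{The construction of the functions}

We work on $\RCD$ spaces, since this class is closed under limits and under splitting off a line. There are three steps.
\begin{enumerate}[(1)]
\item The set where all gradients vanish has dimension at most $N-2$.
\item Statements of this kind pass, in quantitative form, from a limit space to the approximating spaces.
\item After blowing up and splitting off a line, step (1) with $N=n-1$ gives a second independent gradient. This is where $n\ge4$ is needed.
\end{enumerate}

\subsection{Notation and known results}

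Let $(X,d,\m)$ be an $\RCD(-\kappa,N)$ space with $N\ge3$. Let $\cT=\cT(X)$ be the space of compactly supported Lipschitz functions with bounded Laplacian. For a tuple $\bu=(u_0,\dots,u_j)$ put
\[\Gamma_\bu(x,\rho)=\Big(\fint_{B_\rho(x)}\langle\nabla u_a,\nabla u_b\rangle\,d\m\Big)_{a,b}.\]
We use the following known facts, disregarding the trivial case of a one-point space.
\begin{enumerate}[(A)]
\item The Bishop--Gromov and $L^2$ Poincar\'e inequalities hold, spheres have measure zero, and a Sobolev function with $|\nabla u|\le L$ is locally $L$-Lipschitz (see \cite{Ra} and \cite[\S2]{GV}). There are cutoff functions in $\cT$, equal to $1$ on $B_{3/2}(p)$ and supported in $B_2(p)$, with gradient and Laplacian bounded by $C(N,\kappa)$. On manifolds they are smooth \cite{CC,MN}.
\item If $u\in\cT$, then $|\nabla u|\in W^{1,2}$, with norm at most $C(\kappa)(\|u\|_2+\|\Delta u\|_2)$ \cite{Gi2}. By polarization, $\langle\nabla u,\nabla v\rangle\in W^{1,2}$ for $u,v\in\cT$.
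\item Normalized pointed $\RCD(-\kappa,N)$ spaces form a compact class \cite{GMS}. Suppose that $X_i\to X$, and that $\bu_i\to\bu$ locally uniformly with uniformly bounded gradients and Laplacians. Then the Laplacians converge weakly, and $\Gamma_{\bu_i}(x_i,\rho)\to\Gamma_\bu(x,\rho)$ whenever $x_i\to x$ \cite{AH}.

Every $u\in\cT(X)$ is such a limit. Indeed, take $u_i=(1-\Delta)^{-1}g_i$, where the $g_i$ are uniformly bounded and converge strongly in $L^2$ to $(1-\Delta)u$. The $u_i$ converge by \cite{GMS}, and they are uniformly Lipschitz because $|\nabla e^{t\Delta}g|\le C(1+t^{-1/2})\|g\|_\infty$. On manifolds we take $g_i$, and hence $u_i$, smooth.
\item An $\RCD(0,N)$ space carrying a harmonic function with $|\nabla u|\equiv1$ is a product $\R\times Y$, where $Y$ is $\RCD(0,N-1)$ \cite{Gi1,ABS}.
\item Let $\kappa=0$ and let $u$ be harmonic on $B_{2\rho}(x)$. If $u>0$, then $|\nabla\log u|\le C(N)/\rho$ on $B_\rho(x)$ \cite{RJ}. Consequently $|\nabla u|\le C\rho^{-1}\sup|u|$ there, whatever the sign of $u$. For $\beta\ge\frac{N-2}{N-1}$ the function $|\nabla u|^\beta$ lies in $W^{1,2}_{\rm loc}$ and is subharmonic \cite{GV}. Nonnegative subharmonic functions satisfy the Caccioppoli and mean value inequalities \cite{BM}.
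\item A ball $\Omega$ with $\overline\Omega\ne X$ has a positive Dirichlet Green function $G_x(y)$, which is jointly continuous off the diagonal and harmonic in $y\ne x$. Its truncations $\min(G_x,k)$ lie in $W^{1,2}_0(\Omega)$. If $\varphi$ is Lipschitz, compactly supported in $\Omega$ and equal to $1$ near $x$, then $\int\langle\nabla G_x,\nabla\varphi\rangle=1$ \cite{BM,BBL}.
\end{enumerate}

Fix $s>N-2$ and put $\gamma=s-N+2$. For $t\ge0$ define
\[\cC_t(A)=\inf\Big\{\sum_i\rho_i^s:\ A\subset\bigcup_iB_{\rho_i}(x_i),\ \rho_i\ge t\Big\}.\]
The content $\cC_0$ has the same null sets as the Hausdorff measure $\cH^s$. Write $\varphi_{x,\rho}$ for the mean of $\varphi$ over $B_\rho(x)$. The next lemma is a standard maximal function estimate; compare \cite{BPS}.

\begin{lemma}\label{max}
Let $\varphi\in W^{1,2}(X)$, $\lambda>0$, $0<\rho_0\le1$ and $0\le t\le\rho_0$. There is a set $A$ with $\cC_t(A)\le C(N,\kappa,s)\lambda^{-2}\rho_0^\gamma\fint_{B_2(p)}|\nabla\varphi|^2$ such that
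\[\fint_{B_\rho(x)}|\varphi-\varphi_{x,\rho_0}|^2\le\lambda^2\]
for all $x\in\overline B_1(p)\setminus A$ and all positive $\rho\in[t,\rho_0]$.
\end{lemma}

\begin{proof}
Suppose that $\rho^2\fint_{B_\rho(x)}|\nabla\varphi|^2\le c\lambda^2(\rho/\rho_0)^\gamma$ for all these $\rho$, with $c$ small. Then the conclusion at $x$ follows by summing the Poincar\'e inequality over the radii $2^{-k}\rho_0\ge\rho$. At any other $x$, Bishop--Gromov gives a radius $\rho\in[t,\rho_0]$ with
\[\rho^s\le C\lambda^{-2}\rho_0^\gamma\,\rho^N\fint_{B_\rho(x)}|\nabla\varphi|^2\le\frac{C\lambda^{-2}\rho_0^\gamma}{\m(B_2(p))}\int_{B_\rho(x)}|\nabla\varphi|^2.\]
Now apply the Vitali covering lemma.
\end{proof}

For $t=0$, $\rho_0=2^{-k}$ and $\lambda=2^{-k\gamma/4}$, the exceptional sets have summable contents. Hence $\cH^s$-almost every point is an $L^2$ Lebesgue point of $\varphi$. Moreover, $\varphi_{x,\rho}$ converges as $\rho\to0$, uniformly on $\overline B_1(p)$ outside a set of arbitrarily small content.

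Call $\bu$ {\it independent at $x$} if the least eigenvalue of $\Gamma_\bu(x,\rho)$ has positive lower limit as $\rho\to0$. Fix a countable set $\cT_0\subset\cT$ that is dense for the norm $\|u\|_2+\|\Delta u\|_2$, and define the Borel set
\[S_j(X)=\{x:\ \text{no }\bu\in\cT_0^{j+1}\text{ is independent at }x\}.\]
Then
\begin{equation}\label{dense}
\cH^s\big(\{x\in S_j(X):\ \bu\text{ is independent at }x\}\big)=0\qquad\text{for every }\bu\in\cT^{j+1}.
\end{equation}
To see this, approximate each component $u$ by $u^{(k)}\in\cT_0$, so that $\varphi_k=|\nabla(u-u^{(k)})|$ has $W^{1,2}$ norm at most $4^{-k}$. This is possible by (B). Lemma \ref{max} with $t=0$, $\rho_0=1$ and $\lambda=2^{-k}$ shows that $\sup_{\rho\le1}\fint_{B_\rho(x)}\varphi_k^2\to0$ for $\cH^s$-almost every $x$. At such a point, independence of $\bu$ implies independence of $\bu^{(k)}$ for large $k$.

\subsection{One nonvanishing gradient}

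\begin{proposition}\label{one}
If $X$ is $\RCD(0,N)$, $N\ge3$ and $s>N-2$, then $\cH^s(S_0(X))=0$.
\end{proposition}

\begin{proof}
Suppose not. After rescaling we may assume that $\cH^s(S_0\cap B_1(p))>0$ and that the closure of $\Omega=B_5(p)$ is not $X$. For $x\in B_1(p)$ let $G_x$ be the Green function of $\Omega$, and put
\[U_x=|\nabla\log G_x|^{N-2}=\phi^{N-1}G_x^{2-N},\qquad\text{where }\phi=|\nabla G_x|^{\frac{N-2}{N-1}}.\]
The function $(\phi,G)\mapsto\phi^{N-1}G^{2-N}$ is convex, and it is increasing in $\phi$. So (E) and the chain rule show that $U_x$ is subharmonic on $\Omega\setminus\{x\}$. Also by (E),
\begin{equation}\label{CY}
U_x\le C_0\,d(x,\cdot)^{2-N}\qquad\text{on }B_3(p).
\end{equation}
By (E) and (F), $U_x$ depends continuously on $x$ in $L^\infty_{\rm loc}$ away from the pole.

We claim that $S_0\cap B_1(p)$ has a Borel subset $S$ of full $\cH^s$ measure such that every $y\in S$ satisfies
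\begin{gather}
\liminf_{\rho\to0}\m(B_\rho(y))/\rho=0,\label{thin}\\
\lim_{\rho\to0}\|U_x\|_{L^\infty(B_\rho(y))}=0\qquad\text{for all }x\in B_1(p)\setminus\{y\}.\label{vanish}
\end{gather}
The set where \eqref{thin} fails has $\sigma$-finite $\cH^1$ measure, so it is $\cH^s$-null because $s>1$. For \eqref{vanish}, let $x$ first run through a countable dense set, and apply \eqref{dense} to the products of $G_x$ with countably many cutoff functions. For almost every $y\in S_0\cap B_1(p)$ and all these $x\ne y$, we get $\liminf_{\rho\to0}\fint_{B_\rho(y)}|\nabla G_x|^2=0$. The mean value inequality for $|\nabla G_x|^2$ gives \eqref{vanish} for these $x$, and continuity in $x$ gives it for the others.

By Frostman's lemma \cite{Ho}, there is a nonzero measure $\mu$ with compact support in $S$ and $\mu(B_\rho(z))\le C\rho^s$ for all balls. Fix $x_0\in\supp\mu$. The function $U_{x_0}$ is unbounded near $x_0$. Otherwise the functions $\log(1+\min(G_{x_0},k))$ would be uniformly Lipschitz near $x_0$, and $G_{x_0}$ would be Lipschitz there. The identity in (F), applied to a cutoff at scale $\rho$, would then give $1\le C\m(B_\rho(x_0))/\rho$ for all small $\rho$, contrary to \eqref{thin}.

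So there is a closed ball $B'\subset B_1(p)\setminus\{x_0\}$ such that $\fint_{B'}U_x>C_0$ for $x=x_0$, and hence for all $x$ near $x_0$. Restrict $\mu$ to such a neighborhood of $x_0$, at positive distance from $B'$, and normalize it to have mass $1$. Put
\[W=\int U_x\,d\mu(x)\qquad\text{on }O=B_3(p)\setminus\supp\mu.\]
Then $\fint_{B'}W>C_0$. By \eqref{CY} and Caccioppoli's inequality, the $U_x$ are uniformly bounded in $W^{1,2}_{\rm loc}(O)$, so $W$ is subharmonic on $O$.

By \eqref{CY} we have $W\le C_0$ outside $B_2(p)$. Now let $y\in\supp\mu$ and $\lambda>0$. By \eqref{CY} and the growth bound for $\mu$, the poles in $B_\lambda(y)$ contribute at most $C\lambda^\gamma$ to $W$ on $B_\lambda(y)$. The contribution of the other poles to $\|W\|_{L^\infty(B_\rho(y)\cap O)}$ tends to zero with $\rho$, by \eqref{vanish} and dominated convergence. Since $\lambda$ is arbitrary, $W\le C_0$ near $y$.

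Thus the subharmonic function $(W-C_0)_+$ has compact support in $O$, and so it vanishes. This contradicts $\fint_{B'}W>C_0$.
\end{proof}

\subsection{Stability under convergence}

We say that $(X,p)$ has {\it property $P_j(\eta,\Lambda)$} if there is a family of at most $\Lambda$ tuples in $\cT^{j+1}$ such that:
\begin{enumerate}[(i)]
\item every component $u$ is supported in $B_2(p)$ and has $|u|,|\nabla u|,|\Delta u|\le\Lambda$;
\item for each $t\in[0,1/\Lambda]$ there is a set $A$ with $\cC_t(A)<\eta$ such that, for every $x\in B_1(p)\setminus A$, some tuple of the family has $\Gamma_\bu(x,\rho)\ge I$ for all positive $\rho\in[t,1/\Lambda]$.
\end{enumerate}
On a manifold we require the functions to be smooth. The property persists when $\Lambda$ is increased.

\begin{lemma}\label{stab}
Let $(X_i,p_i)\to(X,p)$ be $\RCD(-\kappa,N)$ spaces, with $\cH^s(S_j(X))=0$. For every $\eta>0$ there is $\Lambda$ such that $(X_i,p_i)$ has $P_j(\eta,\Lambda)$ for all large $i$.
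\end{lemma}

\begin{proof}
Choose a union $O$ of open balls with $\sum\rho_l^s<\eta/2$ which contains $S_j(X)$, and such that for every $\bu\in\cT_0^{j+1}$ the matrices $\Gamma_\bu(\cdot,\rho)$ converge uniformly on the compact set $F=\overline B_1(p)\setminus O$. The limits are continuous on $F$. We can therefore choose finitely many tuples, and multiply them by a constant, so that at each point of $F$ one of their limits exceeds $4I$.

Approximate these tuples on $X_i$ as in (C), and multiply by the cutoffs of (A). Then (i) holds with a constant independent of $i$.

Let $\rho_0<\frac12$ be so small that at each point of $F$ one of the matrices $\Gamma_\bu(x,\rho_0)$ exceeds $3I$. The points of $\overline B_1(p)$ where none does form a compact subset of $O$, which is covered by finitely many of the balls. By (C), for large $i$ one of the matrices $\Gamma_{\bu_i}(x,\rho_0)$ exceeds $2I$ at every $x\in B_1(p_i)$ outside corresponding balls of the same radii.

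Finally, apply Lemma \ref{max} on $X_i$, with $\lambda=1/(j+1)$, to the inner products of the gradients. By (B) the exceptional sets have total content $\cC_t\le C\rho_0^\gamma$, where $C$ is independent of $i$, $t$ and $\rho_0$. This is less than $\eta/2$ if $\rho_0$ was chosen small. Now (ii) holds once $1/\Lambda$ is smaller than $\rho_0$ and the finitely many radii.
\end{proof}

\subsection{Two independent gradients}

\begin{proposition}\label{two}
If $X$ is $\RCD(-\kappa,n)$, $n\ge4$ and $s>n-2$, then $\cH^s(S_1(X))=0$.
\end{proposition}

\begin{proof}
We use Federer's blow-up argument in the following form: {\it if at $\cH^s$-almost every point all tangent cones $X'$ have $\cH^s(S_j(X'))=0$, then $\cH^s(S_j(X))=0$.} If this failed, the density theorem \cite[2.10.19]{Fe} would give such a point $x$, a constant $c>0$ and radii $\rho_i\to0$ with $\cC_0(S_j(X)\cap B_{\rho_i}(x))\ge c\rho_i^s$. Apply Lemma \ref{stab}, with $\eta<c$ and $t=0$, to a convergent subsequence of the rescaled spaces. Some tuple in $\cT^{j+1}$ is then independent on a non-null subset of $S_j(X)$, contrary to \eqref{dense}.

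Tangent cones are $\RCD(0,n)$, so Proposition \ref{one} now gives $\cH^s(S_0(X))=0$. Thus almost every $x$ is a Lebesgue point of $|\nabla u|$, with value $c>0$, for some $u\in\cT_0$. The Laplacians of the blow-ups of $u$ at $x$ tend to zero. By (C), every tangent cone at $x$ carries a harmonic function whose gradient has constant length $c$. By (D), the cone is $\R\times Y$ with $Y$ an $\RCD(0,n-1)$ space.

Since $n-1\ge3$, Proposition \ref{one} gives $\cH^{s-1}(S_0(Y))=0$, and therefore $\cH^s(\R\times S_0(Y))=0$. If $v\in\cT_0(Y)$ is independent at $y$, then the pair formed by $v$ and the coordinate of $\R$ is independent along $\R\times\{y\}$, because the two gradients are orthogonal. We multiply these pairs by countably many cutoffs and use \eqref{dense} to get $\cH^s(S_1(\R\times Y))=0$. The blow-up argument with $j=1$ completes the proof.
\end{proof}

\begin{corollary}\label{unif}
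Given $n\ge4$, $s>n-2$, $\kappa\ge0$ and $\eta>0$, there is $\Lambda\ge1$ such that every complete pointed $n$-manifold with $\Ric\ge-\kappa$ has $P_1(\eta,\Lambda)$.
\end{corollary}

\begin{proof}
Otherwise choose $(M_i,p_i)$ without $P_1(\eta,i)$. A convergent subsequence contradicts Proposition \ref{two} and Lemma \ref{stab}.
\end{proof}

\section{The estimate of the Betti numbers}

In this section $M^n$ is complete and $\sec\ge-1$. By Toponogov's theorem we can fix $\tau\in(0,\frac1{100})$ with the following property: if $d(y,a),d(y,b)\le1+3\tau$ and $d(a,b)\ge2-7\tau$, then any minimal geodesics from $y$ to $a$ and to $b$ make an angle of at least $7\pi/8$. Put
\[\nu=\tau/30,\qquad\rho_*=100^{-n-1}\nu,\]
and let $Z\subset M$ be a maximal $\rho_*$-separated set.

\subsection{Regular points}

Call $x$ {\it regular} for a function $f$ if there are $c>0$ and points $a,b$ at distance $1$ from $x$ such that
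\begin{gather}
|f(y)-f(y')|\le c\,(d(y,y')+\nu)\qquad\text{for all }y,y'\in B_2(x),\label{R1}\\
f(a)-f(x)\ge c(1-\nu),\qquad f(x)-f(b)\ge c(1-\nu).\label{R2}
\end{gather}
The following criterion uses the almost splitting technique of Cheeger and Colding \cite{CC}.

\begin{lemma}\label{crit}
There is $\delta=\delta(n)>0$ such that $x$ is regular for a smooth function $f$ whenever
\[\fint_{B_{10}(x)}|\Hess f|^2+\sup_{B_{10}(x)}|\Delta f|^2<\delta\fint_{B_{10}(x)}|\nabla f|^2.\]
\end{lemma}

\begin{proof}
Normalize the last mean to be $1$; we take $c=1$. The Poincar\'e inequality gives $\fint_{B_{10}(x)}(|\nabla f|-1)^2\le C\delta$. The gradient estimate for Poisson's equation \cite{RJ} gives $|\nabla f|\le C(n)$ on $B_5(x)$. Let $\lambda>0$ be small, and take $\delta$ small in terms of $\lambda$.

By the segment inequality \cite{CC}, any $y,y'\in B_2(x)$ are within $\lambda$ of the endpoints of a minimal geodesic along which $\int\big||\nabla f|-1\big|\le\lambda$. This gives \eqref{R1}.

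On $B_1(x)$ the field $\nabla f$ has divergence at most $1$ in absolute value. Follow its trajectories from $B_\lambda(x)$ until they reach distance $1$ from $x$, or until time $2$. Averaging over the starting points, we find a trajectory, of duration $T$, on which $\int\big||\nabla f|-1\big|\le\lambda$. Its length is at most $T+\lambda$, and $f$ increases along it by at least $T-2\lambda$. By \eqref{R1} we have $T<2$. So it ends at a point $a$ with $d(x,a)=1$ and $f(a)-f(x)\ge1-C\lambda$. The field $-\nabla f$ gives $b$ in the same way.
\end{proof}

\subsection{A Morse inequality}

\begin{proposition}\label{morse}
Let $r\ge1$, and let $f$ be a continuous function with $\overline B_r(p)\subset\{f<l\}\subset B_{2r}(p)$ for some $l\in\R$. Then
\[\sum_kb_k(p,r)\le C(n)\,\#\{z\in Z\cap B_{3r}(p):\ z\text{ is not regular for }f\}.\]
\end{proposition}

Nothing is assumed about $f$ near the other points, so we cannot control the topology of its sublevel sets. We argue with chain maps instead. The topological input is Gromov's local estimate \cite{G,Ab}: {\it if $\sec\ge-1$ and $t\le1$, then $H_*(B_t(x))\to H_*(B_{5t}(x))$ has rank at most $C(n)$.}

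\begin{proof}
Triangulate $M$ with simplices of diameter less than $\rho_*$, so finely that the finite subcomplex $D$ of simplices contained in $\{f<l\}$ contains $\overline B_r(p)$. For each simplex $\sigma$ choose $z(\sigma)\in Z$ with $\sigma\subset B_{2\rho_*}(z(\sigma))$. Let $C_*(z,t)$ be the chain complex spanned by the simplices contained in $B_t(z)$. For $\rho_*\le t\le1$, the inclusion $C_*(z,t)\subset C_*(z,6t)$ has rank at most $C(n)$ in homology.

\medskip
\noindent{\bf Claim 1}\quad There are a chain map $P=1-\partial H-H\partial$ and subspaces $E_k(z)\subset C_k(z,\nu)$, of dimension at most $C(n)$, such that $P\sigma\in E_k(z(\sigma))$ for every $k$-simplex $\sigma$.
\medskip

This is a chain level version of Gromov's covering argument. Put $t_k=100^{k+1}\rho_*$, so that $t_n=\nu$. We construct $H$ and $E_k$ by induction on $k$, with $H\sigma\in C_{k+1}(z(\sigma),t_k)$ and $E_k(z)\subset C_k(z,t_k)$. In degree $-1$ both are zero. Given $z$, put
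\[E'=\sum_{d(z',z)<4\rho_*}E_{k-1}(z'),\qquad W=\{w\in C_k(z,t_k/6):\ \partial w\in E'\}.\]
The subspace $W\cap\partial C_{k+1}(z,t_k)$ has codimension at most $\dim E'+C(n)$ in $W$. Let $E_k(z)$ be a complement. If $z(\sigma)=z$, then $w=\sigma-H\partial\sigma$ lies in $C_k(z,t_{k-1}+4\rho_*)$, and $\partial w=P\partial\sigma\in E'$. So $w\in W$, and we can choose $H\sigma$ with $w-\partial H\sigma\in E_k(z)$. This proves Claim 1.

\medskip
Let $Z'$ be the set of regular points in $Z\cap B_{3r}(p)$.

\medskip
\noindent{\bf Claim 2}\quad There is a map $\Phi:M\to M$, homotopic to the identity, such that for every $z\in Z'$ we have $f<\inf_{B_\nu(z)}f$ on the $\nu$-neighborhood of $\Phi(B_\nu(z))$.
\medskip

For $z\in Z'$ fix $c_z,a_z,b_z$ as in \eqref{R1} and \eqref{R2}. If $z,z'\in Z'$ and $d(z,z')\le6\tau$, then $c_z(1-\nu)\le f(a_z)-f(z)\le c_{z'}(1+\nu)$. Hence
\[c_z\big(d(a_z,b_{z'})+\nu\big)\ge f(a_z)-f(b_{z'})\ge c_z\big[(1-\nu)-(6\tau+\nu)+(1-3\nu)\big],\]
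and so $d(a_z,b_{z'})\ge2-7\tau$.

For $y\in M$, consider the initial unit vectors of all minimal geodesics from $y$ to the points $b_z$ with $z\in Z'$ and $d(y,z)\le3\tau$. By the choice of $\tau$, they all lie within $\pi/8$ of one vector, namely the opposite of a direction to one of the corresponding points $a_z$. As $y$ varies they form a compact subset of $TM$. A partition of unity therefore gives a smooth compactly supported field $V$, with $|V|\le1$, whose inner product with each of them exceeds $\frac12$.

Let $\Phi$ be the flow of $V$ at time $\tau$. Along a trajectory starting in $B_\nu(z)$, the distance to $b_z$ decreases at rate at least $\frac12$. So if $y$ is within $\nu$ of $\Phi(B_\nu(z))$, then $d(y,b_z)\le1+2\nu-\tau/2$, and
\[f(y)\le f(b_z)+c_z(1+3\nu-\tau/2)\le f(z)-11c_z\nu.\]
On the other hand, $f\ge f(z)-2c_z\nu$ on $B_\nu(z)$. This proves Claim 2.

\medskip
Choose a cellular approximation of $\Phi$ which maps each $\sigma$ into the smallest subcomplex containing $\Phi(\sigma)$. Let $\Phi_\#$ be its chain map, and put $T=\Phi_\#P$. Then $1-T=\partial K+K\partial$ for some $K$.

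On $C_*(D)$ write $T=N+S$, where $N\sigma=T\sigma$ if $z(\sigma)\in Z'$, and $N\sigma=0$ otherwise. By the two claims, $f<\min_\sigma f$ on the support of $N\sigma$. So $N$ maps $C_*(D)$ to itself and is nilpotent. By Claim 1, the rank of $S:C_*(D)\to C_*(M)$ is at most $C(n)$ times the number of points of $Z\cap B_{3r}(p)$ that are not regular.

Let $w$ be a cycle in $D$, and put $v=(1-N)^{-1}w$. Suppose that $Sv=0$ and $S\partial v=0$. Then $w=(1-T)v$, and
\[(1-N)\partial v=(1-T)\partial v=\partial w=0.\]
Hence $\partial v=0$ and $w=\partial Kv$. So, subject to at most $2\operatorname{rank}S$ linear conditions, every cycle in $D$ bounds in $M$. Thus $H_*(D)\to H_*(M)$ has rank at most $2\operatorname{rank}S$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

Replacing $r$ by $100r$ and $\kappa$ by $10^4\kappa$, we may assume $r\ge100$. Put $s=n-2+\varepsilon/2$. Let $\Lambda$ be given by Corollary \ref{unif} for the Ricci bound $-144\kappa$ and $\eta=4^{-s}/2$. Constants below depend only on $n,\kappa,\varepsilon$.

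For each integer $j$ fix a maximal $2^j$-separated set, and call the balls of radius $2^{j+1}$ about its points {\it standard}. Every ball of radius $\rho$ lies in a standard ball of radius between $\rho$ and $4\rho$.

Let $B=B_\rho(x)$ be standard, with $10\Lambda\le\rho\le12r$. Apply Corollary \ref{unif} at scale $\rho$, with $t=10/\rho$. It attaches to $B$ at most $\Lambda$ pairs of smooth functions, supported in $B_{2\rho}(x)$, with
\begin{equation}\label{size}
|u|\le C\rho,\qquad|\nabla u|\le C,\qquad|\Delta u|\le C/\rho.
\end{equation}
It also gives standard balls of radii $\rho_i\ge10$ with $\sum\rho_i^s\le\rho^s/2$, which we call the children of $B$. At every $z\in B$ outside the children, one of the pairs satisfies
\begin{equation}\label{served}
\Gamma_\bu(z,10)\ge I.
\end{equation}

Start with a standard ball containing $B_{3r}(p)$, of radius between $3r$ and $12r$. Pass repeatedly to children, stopping at balls of radius less than $10\Lambda$. This gives a finite family of standard balls with
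\begin{equation}\label{tree}
\sum\rho^s\le2(12r)^s.
\end{equation}
The terminal balls contain at most $Cr^s$ points of $Z$ in all. At every other $z\in Z\cap B_{3r}(p)$, some pair satisfies \eqref{served}.

Let $u_1,\dots,u_m$ be the components of all the pairs, each ball of the family being used once. A ball of radius $10$ meets the supports of at most $C$ functions of each scale, so of at most $C\log r$ functions altogether. Summing over the scales also gives $\sum_{a\ge1}|u_a|\le C_1r$.

Let $\varphi$ be the cutoff of (A) at scale $r$ about $p$. Then $u_0=-3C_1r\varphi$ satisfies \eqref{size} with $\rho=r$. For $\xi\in[-1,1]^m$ put
\[f_\xi=u_0+\sum_{a\ge1}\xi_au_a.\]
Then $\overline B_r(p)\subset\{f_\xi<-C_1r\}\subset B_{2r}(p)$. For every $\xi$, the left side of the inequality in Lemma \ref{crit} at a point $z$ is at most
\[h(z)=C\log r\,\sum_{a\ge0}\Big(\fint_{B_{10}(z)}|\Hess u_a|^2+\sup_{B_{10}(z)}|\Delta u_a|^2\Big).\]

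Consider one function $u$, of scale $\rho$ and center $x$. Bochner's formula and \eqref{size} give $\int|\Hess u|^2\le C\rho^{-2}\vol B_{2\rho}(x)$. The balls $B_{10}(z)$, $z\in Z$, have bounded overlap. By Bishop--Gromov, at most $C\rho^n$ of them meet $\supp u$, and each of these has volume at least $c\rho^{-n}\vol B_{2\rho}(x)$. So $u$ contributes at most $C\rho^{n-2}\log r$ to $\sum_zh(z)$. By \eqref{tree},
\[\sum_{z\in Z}h(z)\le Cr^s\log r.\]

Now choose $\xi$ uniformly at random. Suppose that $(u_a,u_b)$ satisfies \eqref{served} at $z$. If $z$ is not regular for $f_\xi$, then $\fint_{B_{10}(z)}|\nabla f_\xi|^2\le h(z)/\delta$ by Lemma \ref{crit}. When the other coordinates of $\xi$ are fixed, \eqref{served} confines $(\xi_a,\xi_b)$ to a set of diameter at most $2\sqrt{h(z)/\delta}$. So this event has probability at most $Ch(z)$.

The expected number of points of $Z\cap B_{3r}(p)$ that are not regular is therefore at most $Cr^s\log r\le Cr^{n-2+\varepsilon}$. Choose $\xi$ for which this bound holds, and apply Proposition \ref{morse}. \qed

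\section{The construction of the metrics}

As in \cite{P,Me,J}, the topology is inserted near a sharp edge. Here the edge has dimension $n-2$, and the handles are spread along it with almost full density. Again there are three steps.
\begin{enumerate}[(1)]
\item We shorten the orbits of a rotation of a positively curved manifold. Its fixed point set becomes the edge.
\item At scale $R$, a conformal change makes the Ricci curvature nearly of order $\rho^{-2}$ in all directions at distance about $\rho=R^{o(1)}$ from the edge.
\item We insert a handle in each of about $(R/\rho)^{n-2}$ cells of size $\rho$.
\end{enumerate}

Write $\cD U=\Hess U+\frac{\Delta U}{n-2}\,g$. For $U>0$, the Ricci tensor of $\tilde g=U^{2/(n-2)}g$ satisfies
\begin{equation}\label{conf}
U\Ric_{\tilde g}=U\Ric_g-\cD U+\tfrac{n-1}{n-2}\,U^{-1}dU^2\ \ge\ U\Ric_g-\cD U.
\end{equation}
In this section $R$ is large, $L=\log R$, and constants depend only on $n$.

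\subsection{The edge}

Consider a rotationally symmetric metric
\[dt^2+u(t)^2\big(d\psi^2+\cos^2\psi\,g_{S^{n-3}}+\sin^2\psi\,d\vartheta^2\big)=\bar g+y^2d\vartheta^2,\qquad y=u(t)\sin\psi,\]
where $0\le\psi\le\frac\pi2$ and $\vartheta\in\R/2\pi\mathbb Z$. For the open example we take $\R^n$, and for the closed examples we take $S^n$, with respectively
\[u(t)=\int_0^t\Big(\frac12+\frac1{2\log(e+x^2)}\Big)dx\qquad\text{and}\qquad u(t)=2R\sin\frac t{2R}.\]
The curvature operator of $\bar g$ and the tensor $-y^{-1}\Hess_{\bar g}y$ both have the eigenvalues $-u''/u$ and $(1-u'^2)/u^2$, which are positive and bounded. On the shell $R\le t\le2R$ they lie between $c(RL)^{-2}$ and $CR^{-2}$, and $u'\ge\frac12$. So on the shell
\begin{equation}\label{y}
\tfrac12\le|\nabla y|\le1,\qquad|\Hess_{\bar g}y|\le CyR^{-2},\qquad|\langle\nabla t,\nabla y\rangle|\le CyR^{-1}.
\end{equation}

Put $a=20n$ and
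\[\Psi(y)=\int_0^y\frac{dx}{\log^a(e+x^2)},\qquad g_1=\bar g+\Psi(y)^2d\vartheta^2.\]
The metric $g_1$ is smooth because $\Psi$ is odd and $\Psi'(0)=1$. The function $\Psi$ is concave for $y\ge0$ and comparable to $y\Psi'$. For $y\ge2$, the ratio $-\Psi''/\Psi$ is comparable to $(y^2\log y)^{-1}$.

The curvature operator of $g_1$ is the direct sum of that of $\bar g$ and
\[-\frac{\Hess_{\bar g}\Psi}\Psi=-\frac{\Psi'}\Psi\Hess_{\bar g}y-\frac{\Psi''}\Psi\,dy^2.\]
Hence $g_1$ has positive bounded curvature. Let $\Pi$ be the quadratic form of the orthogonal projection onto the span of $\nabla y$ and $\partial_\vartheta$. On the part of the shell where $y\ge2$,
\begin{equation}\label{ric1}
\Ric_{g_1}\ge\frac c{R^2L^2}\,g_1+\frac c{y^2L}\,\Pi.
\end{equation}

\subsection{Ricci curvature near the edge}

Define $\rho$ by $\log\rho=L^{1-\frac1{2n}}$. For $\rho\le y\le5\rho$, the function $\Psi(y)$ is then comparable to $\rho L^{10-a}$.

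Fix a smooth nondecreasing function $\zeta$, equal to $0$ on $[0,1]$ and to $1$ on $[5,\infty)$, with $\zeta'\ge\frac14$ on $[2,4]$. Let $\chi$ be a fixed cutoff function of $t/R$, supported in $(1,2)$ and equal to $1$ on $[\frac54,\frac74]$. Put
\[\phi(y)=-L^{-a}\int_0^y\frac{\zeta(x/\rho)}{\Psi(x)}\,dx,\qquad U=1+L^{-4}\chi\phi,\qquad g_2=U^{\frac2{n-2}}g_1.\]
Thus $g_2=g_1$ outside the shell and where $y\le\rho$. On the shell $\Psi\ge cyL^{-a}$, so
\[|\phi|\le CL,\qquad|\phi'|\le Cy^{-1},\qquad|\phi''|\le Cy^{-2}.\]
Together with \eqref{y}, this gives, for the metric $g_1$,
\begin{align*}
\Hess\phi&\le Cy^{-2}\,\Pi+CR^{-2}g_1,\\
\Delta\phi&=|\nabla y|^2\frac{(\Psi\phi')'}\Psi+\phi'\Delta_{\bar g}y\le-\frac{\zeta'(y/\rho)}{4L^a\rho\Psi}+CR^{-2},\\
|\Hess\chi|+|\langle\nabla\chi,\nabla\phi\rangle|&\le CR^{-2},\\
2\,d\chi\,d\phi&\le d\chi^2+d\phi^2\le CR^{-2}g_1+Cy^{-2}\,\Pi.
\end{align*}
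Therefore $|U-1|\le CL^{-3}$ and
\[\cD U\le\frac C{R^2L^3}\,g_1+\frac C{y^2L^4}\,\Pi-\frac{c\chi\,\zeta'(y/\rho)}{L^{a+4}\rho\Psi}\,g_1.\]
For large $R$ the first two terms are absorbed by \eqref{ric1}. We now apply \eqref{conf}.
\vspace{0.2cm}

\noindent{\bf Conclusion}\quad The metric $g_2$ has positive Ricci curvature and $|\sec|\le C$. Moreover,
\begin{equation}\label{ric2}
\Ric_{g_2}\ge cL^{-14}\rho^{-2}\qquad\text{on }E=\big\{\tfrac54R\le t\le\tfrac74R,\ 2\rho\le y\le4\rho\big\}.
\end{equation}

\subsection{The handles}

The next lemma is proved in Appendix \ref{app}. Let $2\le q\le n-2$ and $j=n-2-q$. Let $D$ be the closed unit ball of $\R^{n-1}$, and let $\Sigma\subset D$ be the sphere of radius $\frac12$ in $\R^{j+1}\times\{0\}$.

\begin{lemma}\label{handle}
Let $g=\hat g+\theta^2\ell^2d\vartheta^2$ be a warped product on $D\times S^1$. Assume that $\hat g$, $\hat g^{-1}$ and $\log\ell$ have $C^3$ norm at most $A$, that $\ell=1$ on $\Sigma$, and that $\Ric_g\ge\alpha$ with $0<\alpha\le1$. Remove the part over a tube $\Sigma\times D^{q+1}$, and glue in $\Sigma\times S^q\times D^2$ so as to fill in the circles.

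If $0<\theta\le c(n,A)\alpha^n$, then the resulting manifold has an $S^1$-invariant metric, equal to $g$ near the boundary, with $\Ric>0$, $|\sec|\le C(n,A)\theta^{-2}$ and diameter at most $C(n,A)$.
\end{lemma}

On the orbit space of $E$ we use the following coordinates: first $t/\rho$, then $R/\rho$ times local coordinates of $S^{n-3}$, and last $y/\rho$. This orbit space contains at least $c(R/\rho)^{n-2}$ disjoint coordinate unit balls centered on $\{y=3\rho\}$.

Over each ball, $\rho^{-2}g_2$ has the form required in Lemma \ref{handle}, with $A=A(n)$. Indeed, on $E$ the length of the circles depends only on $y$, so it is constant on $\Sigma$. By \eqref{ric2} we may take $\alpha=cL^{-14}$, while $\theta$ is comparable to $L^{10-20n}$. Since $20n-10>14n$, the lemma applies for large $R$.

Divide the balls as evenly as possible among $q=2,\dots,n-2$, and insert the handles. In the original scale they have diameter at most $C\rho$ and curvature at most $C(\theta\rho)^{-2}\le C$.

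\subsection{Proof of Theorem \ref{th2} and Corollary \ref{cor}}

In the closed case we carry out the construction on one shell, and obtain a manifold of diameter at most $CR$. In the open case we carry it out on the shells with $R=2^i$, for all large $i$. The modifications have disjoint supports. In both cases we get a complete manifold $M$ with $\Ric>0$ and $|\sec|\le C$.

The orbit space $M/S^1$ is a disc or a half-space of dimension $n-1$, with open tubes about the spheres $\Sigma$ removed. For fixed $q$, choose one meridian $S^q$ on each tube of that type. These meridians are linearly independent in $H_q(M/S^1)$ over any field, as their linking numbers with the spheres $\Sigma$ show. The projection $M\to M/S^1$ has the section $\vartheta=0$, so their lifts are independent in $H_q(M)$.

The meridians of the shell of scale $R$ lie within distance $CR$ of the point $p=\{t=0\}$. Hence
\[b_q(p,CR)\ge cR^{n-2}\exp\big(-(n-2)(\log R)^{1-\frac1{2n}}\big),\qquad2\le q\le n-2.\]
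Rescale by a constant to make $|\sec|\le1$, and take $R$ comparable to a small multiple of $r$. This proves Theorem \ref{th2}.

For Corollary \ref{cor}, multiply the metric by $1+K$ and apply Theorem \ref{th1} with $r=(D+1)\sqrt{1+K}$. The closed examples, rescaled to diameter $D$, show that the exponent is optimal. \qed

\appendix

\section{The construction of the handle}\label{app}

We prove Lemma \ref{handle}. The topological operation is of the kind used by Sha and Yang \cite{SY}, and the use of the Riemannian Schwarzschild metric to fill in short circles goes back to Anderson \cite{An2}. We need a version in which the circles have variable length and $\theta$ depends polynomially on $\alpha$. Constants depend on $n$ and $A$.

An orthonormal normal frame of $\Sigma$ gives tubular coordinates $(v,x)\in\Sigma\times\R^{q+1}$ for $r=|x|\le3r_0$, where $r_0$ is a small constant. Put $w=\theta\vartheta$, and let $g_\Sigma$ be the induced metric on $\Sigma$. Then
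\[g=g_0+k,\qquad g_0=g_\Sigma+dx^2+dw^2,\qquad|k|\le Cr,\qquad|\partial k|+|\partial^2k|\le C.\]

Put $\mu=(q-1)\theta/2$ and $V=1-(\mu/r)^{q-1}$. For $r\ge\mu$ let
\[g_S=g_\Sigma+V\,dw^2+V^{-1}dr^2+r^2g_{S^q}=g_0+h.\]
The period of $w$ is $4\pi/V'(\mu)$, so $g_S$ closes up smoothly at $r=\mu$. It is the product of $g_\Sigma$ with a Ricci-flat metric on $\R^2\times S^q$, on which $r$ is a smooth function. For $r\ge2\mu$ and $i\le2$ we have $|\partial^ih|\le C\theta r^{-1-i}$.

Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[g'=g_0+\chi(r/r_0)\,h+\big(1-\chi(r/2\mu)\big)\,k.\]
This metric equals $g_S$ for $r\le2\mu$, and equals $g$ for $r\ge2r_0$.

\medskip
\noindent{\bf Claim 1}\quad $\Ric_{g'}\ge\alpha-C\theta r^{-2}$ for $r\le2r_0$.
\medskip

For $r\le4\mu$, the cutoff of $k$ changes the curvature of $g_S$ by at most $C/\theta$. This suffices, because $\theta r^{-2}$ is comparable to $1/\theta$ there. For $r\ge r_0$, the difference $g'-g$ is $O(\theta)$ in $C^2$.

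In between, $g'=g_0+h+k$. The coordinate formula for the Ricci tensor bounds the mixed difference
\[\Ric(g_0+h+k)-\Ric(g_0+k)-\Ric(g_0+h)+\Ric(g_0)\]
by $C\sum_{i+l\le2}r^{i+l-2}|\partial^ih||\partial^lk|\le C\theta r^{-2}$. The last two terms of this difference cancel, since both tensors equal $\Ric(g_\Sigma)$. As $g_0+k=g$, Claim 1 follows.

\medskip
Now put $\omega=\frac n{n-1}r^{1-1/n}\chi(r/r_0)$.

\medskip
\noindent{\bf Claim 2}\quad If $r_0$ is small, then $\cD\omega\ge\frac1nr^{-1-1/n}$ for $r\le r_0$, with respect to $g'$.
\medskip

For $g_S$ we have $|\nabla r|^2=V$. The eigenvalues of $\Hess r$ are $V'/2$ (twice), $V/r$ ($q$ times) and $0$ ($j$ times), and all are nonnegative. Since $rV'=(q-1)(1-V)$, for $g_S$ we get
\[\cD\omega\ge\frac{r^{-1/n}}{n-2}\Big(V'+\frac{qV}r-\frac{(n-1)V}{nr}\Big)\ge\frac{q-1}{n-2}\,r^{-1-1/n}.\]
For $r\le r_0$, the difference $g'-g_S$ is $O(r)$ and has bounded first derivatives. So it changes $\cD\omega$ by $O(r^{-1/n})$. This proves Claim 2.

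\medskip
Finally, put $U=1-A'\theta^{1/n}\omega$, with $A'$ a large constant, and take the metric $U^{2/(n-2)}g'$. For small $\theta$ we have $\frac12\le U\le1$. Since $r\ge\theta/2$,
\[\theta r^{-2}\le2\theta^{1/n}r^{-1-1/n}.\]
By \eqref{conf} and the two claims, the Ricci curvature is positive for $r\le r_0$ once $A'$ is large. For $r_0\le r\le2r_0$, the right side of \eqref{conf} is at least $\alpha/2-C\theta^{1/n}$, which is positive when $\theta\le c\alpha^n$. Elsewhere the metric is $g$. The bounds on the curvature and the diameter follow from those of $g_S$ and the estimates for $h$, $k$ and $\omega$. \qed

\end{document}
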